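\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection.\alph{subsection}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Good}{\mathsf{Good}}
\newcommand{\Mix}{\mathsf{Mix}}
\newcommand{\Area}{\operatorname{Area}}

\title{The Scaling Limit of the Planar Minimal Spanning Tree\\ as a Metric Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimal spanning tree of the triangular lattice, with its graph distance, its counting measure and its embedding in the plane, is shown to converge to a random real tree. There is a constant $D\in(1,2)$ such that:
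i) a branch of diameter $n$ has length of order $n^{D+o(1)}$,
ii) the limiting distance is the $D$-dimensional Minkowski content of the connecting branch,
iii) every branch of the limit has Hausdorff dimension $D$, and
iv) the random walk on the tree, run for times $n^{2+D+o(1)}$, converges to a diffusion.
On the square lattice, the metric and the walk converge along every sequence along which the tree converges as a collection of curves. The proofs rest on quasi-multiplicativity and loss of memory for the event that a long branch visits a given small set.
\end{abstract}

\tableofcontents

\section{Introduction}

A spanning tree of a planar lattice is both a collection of curves in the plane and a metric space. Aizenman, Burchard, Newman and Wilson \cite{ABNW} formulated scaling limits from the first point of view. For the minimal spanning tree they proved tightness and bounded the dimensions of the branches away from $1$ and $2$. Garban, Pete and Schramm \cite{GPS3} later proved that on the triangular lattice the limit is unique. These results do not determine the lengths of the branches. To our knowledge it has remained open whether the lengths have a growth exponent, whether the branches share one dimension, and whether the tree has a limit as a metric space. We answer these three questions affirmatively.

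\subsection{Two minimal spanning trees}

The following models are built from independent \emph{labels}, uniform on $[0,1]$.
\begin{itemize}
\item[TRI] \emph{(Triangular lattice, as in \cite{GPS3}.)} Each site $x$ has a label $u_x$. The edge $\{x,y\}$ has weight $(u_x\vee u_y,\,u_x\wedge u_y)$, and weights are compared lexicographically.
\item[SQ] \emph{(Square lattice, as in \cite{ABNW}.)} Each edge has a label, which is its weight.
\end{itemize}
An edge belongs to the minimal spanning tree $T$ when its ends are not joined by a path of lighter edges. The path in $T$ from $x$ to $y$ is denoted by $T[x,y]$.

Let $\F_n$ be the collection of finite subtrees of $n^{-1}T$, with the topology of \cite{ABNW}. Convergence of $\F_n$ includes Hausdorff convergence of the set of branches, viewed as curves. We use two known results.
\begin{itemize}
\item For TRI, $\F_n$ converges in law to a limit $\F$ which is invariant under translations, rotations and dilations \cite[Theorem 1.1]{GPS3}. For SQ the sequence is tight \cite[Theorem 1.1]{ABNW}.
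\item In any subsequential limit, almost surely every nonconstant branch has Hausdorff dimension greater than one. This is \cite[Theorem 1.1(iv)]{ABNW}, based on the criterion of \cite{AB}. The verification of that criterion in \cite[Section 7]{ABNW} uses only the lattice symmetry and property (T1) below, and applies to both models.
\end{itemize}

Metric limits are known for the minimal spanning tree of the complete graph \cite{ABGM}, for the planar uniform spanning tree \cite{BCK,HS,LV}, and for planar critical percolation clusters \cite{DMMY}. The planar results have conformal invariance at their disposal. That symmetry is not expected for the minimal spanning tree, and we know of no prediction for the exact dimension of its branches (cf.\ \cite[Section 1.1]{GPS3}). Simulations give $1.22\pm0.01$ \cite{DD}.

\subsection{Statement of the main results}

We identify the sites with $\Z^2$ through a lattice basis $e_1,e_2$ (at angle $\pi/3$ for TRI), and let $|\cdot|$ be the maximum norm in these coordinates. Put
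\[
B(z;r)=\{v:|v-z|\le r\},\qquad A(z;r,R)=\{v:r\le|v-z|\le R\},
\]
and omit $z$ when it is $0$. Area is normalized to be one per site. The Euclidean $\eps$-neighborhood of a set $\gamma$ is $\gamma^\eps$, and $\#\gamma$ is the number of sites in $\gamma$. Our unit of length is
\begin{equation}\label{eq:Ln}
L_n=\E\,\#(\gamma_n^*\cap V_n),\qquad\text{where }\ \gamma^*_n=T[0,5ne_1],\quad V_n=A(2n,3n).
\end{equation}

Let $\mathbf T_n$ be the tree $T$ rooted at $0$, with the graph distance divided by $L_n$, with mass $n^{-2}$ at each site, and with the embedding $v\mapsto v/n$. We use the spatial Gromov--Hausdorff-vague topology \cite[Section 7]{Cro}. Convergence means that the balls of almost every radius about the root converge in the Gromov--Hausdorff--Prokhorov sense, together with their embeddings.

\begin{thm}\label{thm:main1}
The following hold for TRI.
\begin{itemize}
\item[i.] \emph{(Existence of the limit)} $\mathbf T_n$ converges in law, jointly with $\F_n$, to a limit $\mathbf T=(\mathcal T,d,\mu,o,\phi)$ which is a measurable function of $\F$. Here $(\mathcal T,d)$ is a real tree with compact balls, $\mu$ has full support, and $\phi$ is continuous and maps $\mu$ to area.
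\item[ii.] \emph{(Growth exponent)} There is $D\in(1,2)$ such that $L_{\lfloor bn\rfloor}/L_n\to b^D$ for all $b>0$. In particular $L_n=n^{D+o(1)}$.
\item[iii.] \emph{(Length is Minkowski content)} For fixed points $x,y$ of the plane, let $\gamma(x,y)$ be the branch of $\F$ joining them and $d(x,y)$ its length in $\mathbf T$. There is a constant $c_0\in(0,\infty)$ such that
\[
d(x,y)=c_0\lim_{\eps\to0}\eps^{D-2}\Area\big(\gamma(x,y)^\eps\big)\quad\text{in probability}.
\]
\item[iv.] \emph{(Invariance)} For every $b>0$ and rotation $O$, the space $(\mathcal T,b^Dd,b^2\mu,o,bO\phi)$ has the law of $\mathbf T$.
\end{itemize}
\end{thm}

For the second result, let $a(R)$ be the probability that the origin lies on a path of the minimal spanning tree of $B(R)$ with both ends on the boundary $\partial B(R)$.

\begin{thm}\label{thm:main2}
The following hold for TRI, with the same $D$.
\begin{itemize}
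\item[i.] \emph{(Crossing exponent)} $a(n)\asymp L_n/n^2$, so that $a(n)=n^{D-2+o(1)}$.
\item[ii.] \emph{(Dimension)} Almost surely, every nonconstant branch of $\F$ has Hausdorff dimension exactly $D$.
\item[iii.] \emph{(Random walk)} Let $X$ be the walk on $T$, started at $0$, which crosses each adjacent edge at rate one. The annealed law of $(n^{-1}X_{n^2L_nt})_{t\ge0}$ converges to that of the image under $\phi$ of Brownian motion on $(\mathcal T,d,\mu)$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:main3}
For SQ one has $a(n)\asymp L_n/n^2$, and Theorems \ref{thm:main1}(i) and \ref{thm:main2}(iii) hold along every sequence along which $\F_n$ converges in law. If $\F_n$ converges along the full sequence, then Theorem \ref{thm:main1}(i--iii) and Theorem \ref{thm:main2} hold for SQ.
\end{thm}

\noindent\textbf{Remarks.} 1) We do not compute $D$. Nor do we prove the conjecture of \cite{ABNW} that SQ and the Euclidean minimal spanning tree have a unique, common limit. It is noted in \cite[Section 1.3]{GPS3} that the convergence proof given there extends to SQ given Cardy's formula on that lattice.

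2) The event that a branch visits a given site is neither monotone nor local, and it involves percolation at a different level on each scale. Two observations make it tractable. First, the event that a \emph{given} path belongs to $T$ is increasing in the labels off the path. Harris's inequality therefore lets us build closed barriers around a branch at bounded cost. Second, the configurations which obstruct this across an annulus of ratio $K$ are of four-arm type and have probability $O(K^{-1-\kappa})$ for some $\kappa>0$. A branch, being connected, visits the center with probability at least of order $K^{-1}$, so the obstructions are negligible.

3) The comparison of a counting measure with a box count in $L^2$ follows the plan of \cite{GPS1}. The gluing of arms goes back to Kesten \cite{Kes}. The weighted norm in Section \ref{sect:memory} is modeled on \cite{HM}, and Lemma \ref{lem:mix} is a variant of the stability estimates of \cite{DSV,GPS2}.

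\subsection{Outline of the paper}

Section \ref{sect:perc} collects facts on minimal trees and percolation, and introduces regular annuli. Section \ref{sect:dec} contains the main construction, which decouples the visit of a branch to a small box from the rest of the branch. Section \ref{sect:cross} derives quasi-multiplicativity and loss of memory, and Section \ref{sect:len} turns these into estimates on lengths. The theorems are proved in Section \ref{sect:conc}. Two percolation estimates are left to the Appendix.

\section{Minimal trees and near-critical percolation}\label{sect:perc}

The proofs are written for TRI. They apply to SQ when ``the labels in $\Lambda$'' is read as the labels of the edges with both ends in $\Lambda$, and the labels of a path as those of its edges. Constants $C,c>0$ may change from line to line. Radii are rounded to integers without comment.

\subsection{Monotonicity}

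An edge is \emph{$p$-open} if its label (for TRI, the larger of its two labels) is at most $p$. A path is $p$-open if all its edges are. For a connected set $\Lambda$, let $T_\Lambda$ be the minimal spanning tree of the induced graph.

Almost surely all $\frac12$-open clusters are finite, and infinitely many $\frac12$-open circuits surround the origin. We always assume this. It ensures that $T_\Lambda$ is a tree also when $\Lambda$ has finite complement, even after finitely many labels are given arbitrary distinct real values. The following are immediate from the definition.
\begin{itemize}
\item[(T1)] If $\Lambda\subset\Lambda'$, a path of $T_{\Lambda'}$ which lies in $\Lambda$ is a path of $T_\Lambda$.
\item[(T2)] If $f$ is an edge of $T_\Lambda[x,y]$, every path in $\Lambda$ from $x$ to $y$ has an edge at least as heavy as $f$. In particular, if some path in $\Lambda$ from $x$ to $y$ is $p$-open, so is $T_\Lambda[x,y]$.
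\item[(T3)] A path of $T_\Lambda$ remains one when labels off the path are raised.
\end{itemize}

To \emph{wire} a box is to give its labels negative values. Whether $T_\Lambda[x,y]$ then meets the box does not depend on the values chosen. By (T3), if $T_\Lambda[x,y]$ meets the box for some labeling of the box, it does so when the box is wired.

\subsection{Percolation estimates}

Let $\alpha_4(r,R)$ be the critical probability of four alternating arms across $A(r,R)$. With a small constant $\theta\le\frac14$, fixed in the Appendix, put
\[
p_\pm(\ell)=\tfrac12\pm\theta\Big/\max_{1\le k\le\ell}k^2\alpha_4(1,k).
\]
The correlation length at these levels is of order $\ell$. We use the following standard facts \cite{Kes,Nol}. In (P1), (P3) and (P4), the level lies in $[p_-(\ell),p_+(\ell)]$, the scales are at most $\ell$, and the constants do not depend on $\theta$.
\begin{itemize}
\item[(P1)] The Russo--Seymour--Welsh bounds hold for open and for closed crossings.
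\item[(P2)] For $R\ge\ell$, except with probability $Ce^{-cR/\ell}$, the annulus $A(R,2R)$ contains a $p_+(\ell)$-open circuit around the origin and has no $p_-(\ell)$-open crossing.
\item[(P3)] The four-arm probability is comparable to $\alpha_4(r,R)$. The latter is quasi-multiplicative, and $c(r/R)^{2-c}\le\alpha_4(r,R)\le C(r/R)^{1+c}$.
\item[(P4)] The probability of three alternating arms in a half-plane, from radius $r$ to $R$, is at most $C(r/R)^2$.
\end{itemize}
For the upper bound in (P3) see \cite{SW}, and Garban's appendix to \cite{SS} for the square lattice. The next two lemmas are proved in the Appendix.

\begin{lem}\label{lem:mix}
For $1\le r\le R\le\ell$, let $\Mix_\ell(r,R)$ be the event that $A(r,R)$ has two disjoint $p_+(\ell)$-open crossings which are not joined in it by a $p_-(\ell)$-open path. Then $\P(\Mix_\ell(r,R))\le C\alpha_4(r,R)$.
\end{lem}

\begin{lem}\label{lem:circ}
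For all $M,\eta>0$ there is $\delta>0$ such that the following holds for large $s$ and all $\ell\ge s$. With probability at least $1-\eta$, every $p_-(\ell)$-open cluster which meets $B(Ms)$ and has diameter at least $s$ contains a circuit surrounding a box of radius $\delta s$.
\end{lem}

Suppose $B(s)$ is surrounded by a $\frac12$-open circuit whose cluster lies in $B(S)$. By (T2), the tree path from a site of $B(s)$ to a site of the circuit stays in $B(S)$. So (P1) gives
\begin{equation}\label{eq:local}
\P\big(T[u,v]\subset B(S)\text{ for all }u,v\in B(s)\big)\ge1-C(s/S)^c .
\end{equation}
Thus moving the ends of a branch slightly changes it only near those ends, with high probability. Consequently, if $\F_n\to\F$ almost surely, $x_n/n\to x$ and $y_n/n\to y$, then $n^{-1}T[x_n,y_n]$ converges in probability, in the Hausdorff distance, to a branch $\gamma(x,y)$ determined by $\F$.

\subsection{Regular annuli}

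\begin{df}
Let $S/s$ be large and put $\ell=S/\log^2(S/s)$. The annulus $A(s,S)$ is \emph{regular} if
\begin{itemize}
\item $A(S/2,S)$ contains a $p_+(\ell)$-open circuit around the origin,
\item $A(S/4,S/2)$ has no $p_-(\ell)$-open crossing, and
\item $\Mix_\ell(2s,\ell)$ fails.
\end{itemize}
\end{df}
This depends only on the labels in $A(2s,S)$. By (P2), (P3) and Lemma \ref{lem:mix}, there is $\kappa>0$ such that
\begin{equation}\label{eq:reg}
\P\big(A(s,S)\text{ is not regular}\big)\le C(s/S)^{1+2\kappa}.
\end{equation}

The \emph{connectivities of radius $S$} record, for every $p$, which pairs of sites of $\partial B(S+1)$ are joined by a $p$-open path in $B(S+1)$.

\begin{lem}\label{lem:reg}
Let $A(s,S)$ be regular and $\Lambda\supset B(S)$. Let $\gamma=T_\Lambda[x,y]$ with $|x|,|y|\ge S$, and write $p_\pm=p_\pm(\ell)$.
\begin{itemize}
\item[i.] The edges of $\gamma$ in $B(S/2)$ are $p_+$-open. Those in $B(2s)$ are $p_-$-open.
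\item[ii.] If $u,v\in B(2s)$ are joined to $\partial B(\ell)$ by $p_+$-open paths of $T_\Lambda$, then $T_\Lambda[u,v]\subset B(S/2)$. This applies in particular to $u,v\in\gamma\cap B(2s)$.
\item[iii.] Neither $\gamma\setminus B(S)$ nor the connectivities of radius $S$ depend on the labels in $B(s)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) An edge of $\gamma$ in $B(S/2)$ lies between two visits to the circuit, so it is $p_+$-open by (T2). If the edge $f$ is in $B(2s)$, each of the two parts of $\gamma\setminus f$ contains a $p_+$-open crossing of $A(2s,\ell)$. These crossings are joined by a $p_-$-open path, so $f$ is $p_-$-open by (T2).

(ii) Stop the two paths at $\partial B(\ell)$. Either they meet, or they contain sites $u',v'$ joined by a $p_-$-open path. In the second case $T_\Lambda[u',v']$ is $p_-$-open and cannot leave $B(S/2)$.

(iii) Compare a labeling of $B(s)$ with one which is pointwise lower. This suffices, since any two labelings have a common lower one. If the path for the lower labeling avoids $B(s)$, the two paths agree by (T3). Otherwise its segments from $x$ and from $y$ up to their first visits $u,v$ to $B(s+1)$ belong to both trees. By (i) they are $p_+$-open in $B(S/2)$. By (ii), both trees join $u$ to $v$ inside $B(S/2)$. So the two paths agree outside $B(S/2)$.

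Now take a $p$-open path between sites of $\partial B(S+1)$ which visits $B(s)$. Necessarily $p>p_-$. If $p\ge p_+$, it can be rerouted along the circuit. Otherwise its first and last crossings of $A(2s,\ell)$ meet or are joined by a $p_-$-open path in that annulus. In each case $B(s)$ can be avoided.
\end{proof}

\section{Decoupling across an annulus}\label{sect:dec}

\subsection{Targets and states}

For $F\subset B(R)$, let $\A_F(R)$ be the event that $F$ is met by a path of $T_{B(R)}$ with both ends on $\partial B(R)$. Its probability $a_F(R)$ decreases in $R$, by (T1).

A \emph{target} of radius $r_0\ge1$ is a set $F$ with $B(r_0/4)\subset F\subset B(r_0)$. We also admit the wired box $B(r_0)$ as a target; probabilities which refer to it are computed after wiring. The target $\{0\}$ gives $a(R)$. For the wired box $B(r)$ we write $\pi(r,R)$ in place of $a_F(R)$. By independence,
\begin{equation}\label{eq:sub}
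a_F(S)\le a_F(s)\,\pi(s,S)\qquad(r_0\le s\le S).
\end{equation}

\begin{df}
A \emph{state} $\sigma$ of radius $S$ consists of two sites $x,y\notin B(S)$, the labels outside $B(S)$, and a set $\Phi$ of labelings of $B(S)$. With $\gamma=T[x,y]$, membership in $\Phi$ must be determined by $\gamma\setminus B(S)$ and the connectivities of radius $S$. The state is \emph{alive} if $\gamma$ meets $B(S)$ for some labeling in $\Phi$.
\end{df}

Given $\sigma$, sample the labels in $B(S)$. For $s\le S$, revealing those outside $B(s)$ produces a random state $\sigma_s$ of radius $s$. Put
\[
Z_F(\sigma)=\P(\Phi,\ \gamma\cap F\ne\emptyset),\qquad b_\sigma(s)=\P(\sigma_s\text{ is alive}).
\]
Then $Z_F(\sigma)=\E Z_F(\sigma_s)\le b_\sigma(s)a_F(s)$ for $F\subset B(s)$.

The following proposition splits off from each state a part on which the visit of $\gamma$ to a small box has a law that does not depend on the state.

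\begin{prop}\label{prop:dec}
Let $K,K_1,K_2$ be large, let $R\ge R_0(K,K_1,K_2)$, and put $r=R/(K_1K_2)$. There exist
\begin{itemize}
\item an event $\In$ and a random set $\Gamma\subset B(r)$, determined by the labels in $B(R)$ and not depending on $K$;
\item an event $\Good$, determined by the labels in $B(KR)\setminus B(R)$, and a number $w(\sigma)$ for each state $\sigma$ of radius $KR$, neither depending on $K_1,K_2$,
\end{itemize}
with the following properties.
\begin{itemize}
\item[i.] For $F\subset B(r)$, the quantity $I_F(R)=\P(\In,\ \Gamma\cap F\ne\emptyset)$ satisfies
\[
I_F(R)\ge c(K_1,K_2)\big[a_F(R)-CK_1^{-1-\kappa}a_F(R/K_1)-CK_2^{-1-\kappa}a_F(r)\big].
\]
\item[ii.] $\P(\Good^c)\le CK^{-1-\kappa}$, and $w(\sigma)\ge c(K)\,\P(\sigma_R\text{ is alive},\ \Good)$.
\item[iii.] With the help of an independent uniform variable one can define an event $J\subset\Phi$ on which $\gamma\cap B(r)=\Gamma$, and such that
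\[
\P(J,\ \Gamma\in\cdot\,)=w(\sigma)\,\P(\In,\ \Gamma\in\cdot\,).
\]
Given that variable and the labels outside $B(r)$, both $J$ and $\Phi\setminus J$ define states of radius $r$. The first is alive with probability at most $w(\sigma)$.
\end{itemize}
Parts (i) and (iii) also hold when a box in $B(r)$ is wired. In particular $Z_F(\sigma)\ge w(\sigma)I_F(R)$ for all targets $F\subset B(r)$.
\end{prop}

The rest of this section is the proof. Throughout, $t=p_-(R)$ and $p=p_+(R)$.

\subsection{Fittings}

We construct an inner and an outer structure which meet in the \emph{collar} $A(R/2,R)$. The collar contains the squares $H_1=[R/2,R]\times[-R/4,R/4]$ and $H_2=-H_1$. Each structure has a radius $\rho$, a region $\Lambda$ and a \emph{band}:
\[
\begin{array}{llll}
\text{inner:}&\rho=R/K_1,&\Lambda=B(\rho),&\text{band}=A(\rho-10\Delta,R);\\[2pt]
\text{outer:}&\rho=R\log^2K,&\Lambda=\{|z|\ge\rho\},&\text{band}=A(R/2,\rho+10\Delta).
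\end{array}
\]
The lengths $\delta\ll\delta'\ll\Delta$ are small fixed multiples of $R$, chosen for each case in Section \ref{sect:fit}.

Fix a $\delta$-net of $\partial B(\rho)$. For each pair $w_1,w_2$ of net points at distance at least $70\Delta$, fix two corridors $O_1,O_2$ in the band. They have width at least $\Delta$ and mutual distance at least $10\Delta$, and $O_i$ contains and joins $B(w_i;2\Delta)$ and $H_i$. We require that $O_i$ meet the collar only in $H_i$ and meet $\Lambda$ only in $B(w_i;2\Delta)$. We also require that its sites within distance $10\Delta$ of $\Lambda$ lie in $B(w_i;20\Delta)$.

\begin{df}
A \emph{fitting} is a pair of disjoint paths $\omega_1,\omega_2$ of $T_\Lambda$, with ends $z_i\in\partial B(\rho)\cap B(w_i;\delta)$ for some such $w_1,w_2$, for which the sets $W_i=\omega_i\cup O_i$ satisfy:
\begin{itemize}
\item[(F1)] the parts of $W_1$ and $W_2$ in the band are at distance at least $10\Delta$;
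\item[(F2)] every $p$-open path in the band which avoids $W_1\cup W_2$ has diameter less than $\Delta$;
\item[(F3)] the $t$-open cluster of $z_i$ within $O_i$ contains crossings of $H_i$ in both directions.
\end{itemize}
\end{df}

We shall use the following consequence of (F2).
\begin{itemize}
\item[$(\dagger)$] Suppose a path is $p$-open in the band, meets $W_1\cup W_2$ at most at its ends, and has a site in $\Lambda$ outside the band. Then it lies in $\Lambda$ and avoids $O_1\cup O_2$.
\end{itemize}
Indeed, such a path cannot come within $8\Delta$ of $\partial B(\rho)$.

Let $\In$ be the event that there is an inner fitting whose paths avoid $B(r+1)$ and whose ends $z_1,z_2$ are joined by a $t$-open path in $\Lambda$. It depends on the labels in $B(r)$ only through the connectivities of radius $r$. With the inner $\Lambda$ and $\rho$, let $\Gamma$ be the set of sites of $B(r)$ which lie on a $p$-open path of $T_\Lambda$ with both ends on $\partial B(\rho)$.

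Let $\Out$ be the event that, with the outer $\rho$, the annulus $A(2\rho,KR)$ is regular, $\Phi$ holds for every labeling of $B(2\rho)$, and there is an outer fitting whose paths start at $x$ and $y$ and satisfy:
\begin{itemize}
\item[$(\star)$] every path in $\Lambda$ from $u\in\omega_1$ to $v\in\omega_2$ which otherwise avoids $\omega_1\cup\omega_2$ has an edge that is not $t$-open and is heavier than all edges of $\omega_1[u,z_1]\cup\omega_2[v,z_2]$.
\end{itemize}
Set $w(\sigma)=\P(\Out)$.

\begin{lem}\label{lem:glue}
On $\In\cap\Out$ we have $\gamma\cap B(r)=\Gamma$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:reg}(i), $\gamma$ is $p$-open in both bands. By (F3) for both fittings, the ends $z_1,z_2$ of the outer fitting are joined by a $t$-open path.

Consider first the outer fitting. The path $\gamma$ has a subpath $\varpi$ from $W_1$ to $W_2$ which otherwise avoids these sets. Suppose $\varpi$ has a site in $\Lambda$ outside the band. By $(\dagger)$ it joins some $u\in\omega_1$ to some $v\in\omega_2$ in $\Lambda$. By $(\star)$ it has an edge heavier than every edge of the route from $u$ to $z_1$ to $z_2$ to $v$, contrary to (T2). So it has no such site. By (F1) and (F2) it is not contained in the band, so it enters $B(R/2)$. By (F2) it then lies in $B(R/2+2\Delta)$. Thus $\varpi$ runs in $B(R)$ from $H_1$ to $H_2$.

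Now consider the inner fitting. Let $\beta$ be the unique path of $T_\Lambda$ which joins $\omega_1$ to $\omega_2$ and otherwise avoids them. Take a subpath of $\varpi$ from $W_1$ to $W_2$ which otherwise avoids these sets. It is not contained in the band, so by $(\dagger)$ and (T1) it equals $\beta$. Hence $\gamma\supset\beta$.

Conversely, follow $\gamma$ in both directions from a visit to $B(r)$. By $(\dagger)$ it reaches $\omega_1\cup\omega_2$ on both sides without leaving $\Lambda$. Since $T_\Lambda$ has no cycle, the subpath so obtained is $\beta$. Hence $\gamma\cap B(r)=\beta\cap B(r)$.

The same argument shows that $\Gamma\subset\beta$. Finally $\beta\cap B(r)\subset\Gamma$, because $T_\Lambda[z_1,z_2]$ is $t$-open and contains $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dec}(iii)]
Let $\zeta$ denote the labels inside the collar. They determine $\Gamma$ and are independent of $\Out$. Given $\zeta$, the events $\In$ and $\Out$ share only the labels of the collar. Both are decreasing in the labels of $H_1\cup H_2$ and increasing in the other labels of the collar. Harris's inequality gives
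\[
\P(\In\cap\Out\mid\zeta)\ge w(\sigma)\,\P(\In\mid\zeta).
\]
Let $J$ be the event that $\In\cap\Out$ occurs and the auxiliary variable is at most the ratio of the right side to the left side. Then $\P(J\mid\zeta)=w(\sigma)\P(\In\mid\zeta)$ for every $\zeta$. The event $J$ depends on the labels in $B(r)$ only through the connectivities of radius $r$. The state it defines can be alive only on $\Out$. Lemma \ref{lem:glue} completes the proof.
\end{proof}

\subsection{The probability of a fitting}\label{sect:fit}

\begin{proof}[Proof of Proposition \ref{prop:dec}(i) and (ii)]
\emph{Choice of scales.} Put $\Delta'=\min(\rho,R)/10$. Let $\eta=K_2^{-2}$ in the inner case and $\eta=K^{-2}$ in the outer case. Choose in turn $\Delta$, $\delta'$ and $\delta$ so small that with probability at least $1-\eta$:
\begin{itemize}
\item[(a)] $A(w;100\Delta,\Delta')$ is regular for every $w$ in a $\Delta$-net of $\partial B(\rho)$;
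\item[(b)] every $z\in\partial B(\rho)$ with a $t$-open path to distance $\Delta/2$ has a $t$-open path in $B(z;\Delta/2)$ to a site at distance $3\delta'$ from $\Lambda$;
\item[(c)] $A(w;\delta,\delta')$ is regular for every $w$ in the $\delta$-net.
\end{itemize}
For (a) and (c) use \eqref{eq:reg}, whose exponent exceeds one. For (b), small neighborhoods of the four corners are unlikely to have an open path to distance $\Delta/4$, by (P1). Elsewhere a failure of (b) produces three half-plane arms from one of $O(\rho/\delta')$ boxes of size $\delta'$, so (P4) applies.

\smallskip\emph{Candidates.} Given $w_1,w_2$, let $\Lambda^+=\Lambda\cup B(w_1;\delta')\cup B(w_2;\delta')$. A \emph{candidate} consists of paths of $T_{\Lambda^+}$ lying in $\Lambda$, of the following form.
\begin{itemize}
\item Inner case: a $t$-open path from $z_1$ to $z_2$ which meets $F$. Its segments $\omega_i$ from $z_i$ to the first visit to $B(r+2)$ must contain all of its sites in the band.
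\item Outer case: disjoint paths $\omega_1,\omega_2$ from $x,y$ to $z_1,z_2$ which satisfy $(\star)$.
\end{itemize}
In both cases we require (F1), that $z_i\in\partial B(\rho)\cap B(w_i;\delta)$, and that $\omega_i$ be $t$-open in $B(w_i;\delta')$. We also require a $t$-open \emph{extension} in $B(w_i;\Delta)$ from $z_i$ to distance $3\delta'$ from $\Lambda$.

\smallskip\emph{Inner candidates exist.} Suppose that (a)--(c) hold, that $A(\rho,R)$ and $A(r,\rho/2)$ are regular, and that a path realizes $\A_F(R)$. Follow it in both directions from a visit to $F$ until it reaches $\partial B(\rho)$, at $z_1$ and $z_2$. This subpath is $t$-open by Lemma \ref{lem:reg}(i) for $A(\rho,R)$. Its part between $\omega_1$ and $\omega_2$ lies in $B(\rho/4)$, by Lemma \ref{lem:reg}(ii) for $A(r,\rho/2)$.

By (a) and Lemma \ref{lem:reg}(ii), no box $B(w;100\Delta)$ of the $\Delta$-net meets both $\omega_1$ and $\omega_2$, since the tree path between them visits $B(r)$. So their sites in the band are at least $80\Delta$ apart, which gives (F1). The extensions exist by (b), and (T1) shows that we have a candidate.

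The event $\A_F(R)$ implies $\A_F(\rho)$, which is independent of the regularity of $A(\rho,R)$. It also implies $\A_F(r)$, which is independent of the other conditions. So the probability that (c) holds and a candidate exists is at least the bracket in (i).

\smallskip\emph{Outer candidates exist.} Let $\Good$ be the event that (a)--(c) hold, $A(2\rho,KR)$ is regular, and $A(\rho/4,\rho/2)$ has no $t$-open crossing. Then $\P(\Good^c)\le CK^{-1-\kappa}$ by \eqref{eq:reg} and (P2).

Suppose $\Good$ holds and $\sigma_R$ is alive. Choose a labeling of $B(R)$ for which $\Phi$ holds and $\gamma$ meets $B(R)$. By Lemma \ref{lem:reg}(iii), $\Phi$ holds for all labelings of $B(2\rho)$. Let $\omega_1,\omega_2$ be the segments of $\gamma$ from $x,y$ to their first visits to $\partial B(\rho)$. As before, (a) gives (F1). By (a) and Lemma \ref{lem:reg}(i), $\omega_i$ is $t$-open in $B(z_i;\Delta)$, so (b) gives the extensions.

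For $u\in\omega_1$ and $v\in\omega_2$, the path $\gamma[u,v]$ crosses $A(\rho/4,\rho/2)$, so its heaviest edge is not $t$-open. A path as in $(\star)$ has an edge at least that heavy, by (T2), and this edge is not on $\omega_1\cup\omega_2$. This proves $(\star)$. We have found a candidate, and its defining properties do not involve the labels in $B(R)$.

\smallskip\emph{From candidates to fittings.} The number of pairs $w_1,w_2$ is bounded, so we may fix one at the cost of a constant factor. Suppose both annuli $A(w_i;\delta,\delta')$ are regular. By Lemma \ref{lem:reg}(ii), the ends $z_i,z_i'$ of any two candidates are joined by $T_{\Lambda^+}$ inside $B(w_i;\delta')$. Hence all candidates have the same part outside these two boxes.

Let $E_\Sigma$ be the event that the two annuli are regular and that there is a candidate for which this part is $\Sigma$. In the outer case include in $E_\Sigma$ the first two conditions of $\Out$. The events $E_\Sigma$ are disjoint.

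Condition on the labels of $\Sigma$, of $\Lambda^+\cap(O_1\cup O_2)$, and of the complement of the band. By (T3), $E_\Sigma$ is increasing in the remaining labels outside the corridors; raising these also preserves $(\star)$. It is decreasing in the remaining labels inside the corridors, which affect only the extensions. The next two events have the same monotonicity and depend only on the remaining labels:
\begin{itemize}
\item every $p$-open path in the band avoiding $\Sigma\cup O_1\cup O_2$ has diameter less than $\Delta$;
\item for $i=1,2$, a $t$-open path runs across $B(w_i;2\Delta)$ at distances in $(\delta',3\delta')$ from $\Lambda$, and its $t$-open cluster in $O_i\setminus\Lambda^+$ crosses $H_i$ in both directions.
\end{itemize}
By (P1) and Harris's inequality, their probabilities are bounded below uniformly in $R$ and $\Sigma$. The first is (F2). The second gives (F3), since the extension must meet the path across $B(w_i;2\Delta)$. By Harris's inequality again, $E_\Sigma$ and these two events occur together with probability at least $c\,\P(E_\Sigma)$, where $c$ depends only on $K$, or on $K_1,K_2$.

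When they do, $\Out$ occurs in the outer case. In the inner case $\In$ occurs and $\Gamma$ meets $F$. Summing over $\Sigma$ proves (i) and (ii).
\end{proof}

\section{Crossing probabilities}\label{sect:cross}

\subsection{A bound on the rate of decay}

The bracket in Proposition \ref{prop:dec}(i) is useful only if $a_F$ does not decay too quickly. We deduce this from the fact that a long path meets many boxes. Write $\Good(v)$ for the translate of $\Good$ by $v$.

\begin{lem}\label{lem:peierls}
Fix a sufficiently large $K$, and let $R\ge R_0$ and $S\ge CR$. With probability at least $1-Ce^{-cS/R}$, every path in $B(10S)$ of diameter at least $S$ meets $B(v;R)$ for at least $cS/R$ points $v\in R\Z^2$ at which $\Good(v)$ holds. The same is true for each translate of $R\Z^2$.
\end{lem}

\begin{proof}
Tile the plane by blocks of side $KR$. Call a block spoiled if $\Good(v)$ fails at more than $K/10$ grid points in it and its eight neighbors. By Markov's inequality this has probability at most $CK^{-\kappa}$, and these events have a bounded range of dependence.

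Let $N=\lfloor S/(KR)\rfloor$. There are at most $C^N$ sets of $N$ blocks in the region which are connected, diagonal contacts allowed. For large $K$, a union bound shows that, except with probability $2^{-N}$, at least half the blocks of each such set are unspoiled. The path visits all the blocks of one such set. On leaving the neighborhood of an unspoiled block it meets at least $K/2$ boxes $B(v;R)$ centered in that neighborhood, and at least $K/4$ of them are good. Each box is counted at most nine times.
\end{proof}

\begin{prop}\label{prop:growth}
The parameters $K_1,K_2$ can be fixed so that the following hold for every target $F$ of radius $r_0$.
\begin{itemize}
\item[i.] $a_F(r_0)\ge c$, and $a_F(s)\le C(S/s)\,a_F(S)$ for $r_0\le s\le S$.
\item[ii.] For $R\ge Cr_0$, $I_F(R)\ge c\,a_F(R)$. Also $I_{\{z\}}(R)\ge c\,a(R)$ for $|z|\le r/2$.
\item[iii.] For $n\ge Cr_0$, $\ \sum_{v\in V_n}\P(\gamma^*_n\text{ meets }v+F)\asymp n^2a_F(n)$. In particular $L_n\asymp n^2a(n)$, and some state of radius $n$ has $Z_F(\sigma)\ge c\,a_F(n)$.
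\end{itemize}
\end{prop}

\begin{proof}
Let $Q_n$ be the sum in (iii); for a wired target, $v+F$ is wired in the term indexed by $v$. Each term is an average of $Z_F$ over states of radius $n$, so $Q_n\le Cn^2a_F(n)$. As $\gamma_n^*$ crosses $V_n$, we have $Q_n\ge cnr_0$. Hence
\begin{equation}\label{eq:triv}
n\,a_F(n)\ge c\,r_0\qquad(n\ge r_0).
\end{equation}
Take $K$ from Lemma \ref{lem:peierls}. Conditioning on the labels outside $B(v;KR)$ and using Proposition \ref{prop:dec}(ii,iii),
\[
\P(\gamma^*_n\text{ meets }v+F)\ge c\,I_F(R)\,\P\big(\gamma^*_n\text{ meets }B(v;R),\ \Good(v)\big).
\]
Sum over $v$, applying Lemma \ref{lem:peierls} to each of the $R^2$ translates of the grid. For a constant $C_1$ which does not depend on $K_1,K_2$, we get
\begin{equation}\label{eq:ext}
Cn^2a_F(n)\ge Q_n\ge c\,nR\,I_F(R)\qquad(n\ge C_1R).
\end{equation}

Let $s_*$ maximize $s\,a_F(s)$ over $[r_0,n]$, and put $R=s_*/C_1$. For $r_0\le s\le R$ we have $a_F(s)\le C_1(R/s)a_F(R)$. So the bracket in Proposition \ref{prop:dec}(i) is at least
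\[
a_F(R)\big[1-CC_1K_1^{-\kappa}-CC_1K_1K_2^{-\kappa}\big].
\]
Choose $K_1$ and then $K_2$ so that this is at least $a_F(R)/2$. If $s_*/r_0$ exceeds a suitable constant, the proposition applies, and \eqref{eq:ext} gives $n\,a_F(n)\ge c\,s_*a_F(s_*)$. Otherwise the same bound follows from \eqref{eq:triv}. This proves (i).

Given (i), the same computation proves the first part of (ii), after enlarging $K_1$ and then $K_2$. It also proves the second part, since $a_{\{z\}}(R)\ge a(2R)$ and $a_{\{z\}}(s)\le a(s/2)$ for $s\ge r$. Finally (iii) follows from (ii) and \eqref{eq:ext} with $R=n/C_1$.
\end{proof}

From now on $K_1,K_2$ are fixed and count as constants.

\subsection{Quasi-multiplicativity}

\begin{prop}\label{prop:qm}
Let $F$ be a target of radius $r_0$ and $\sigma$ a state of radius $S$. Then
\begin{align}
a_F(s)\,b_\sigma(s)&\le C(s/S)^c\,a_F(S)+CZ_F(\sigma)&&(Cr_0\le s\le S),\label{eq:drift}\\
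a_F(S)&\asymp a_F(s)\,\pi(s,S)&&(r_0\le s\le S).\label{eq:qm}
\end{align}
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:dec}(ii) to the states $\sigma_{Ks}$ which are alive. This gives
\[
b_\sigma(s)\le CK^{-1-\kappa}b_\sigma(Ks)+C(K)\,\E w(\sigma_{Ks}).
\]
Moreover $Z_F(\sigma)\ge c\,a_F(s)\,\E w(\sigma_{Ks})$ and $a_F(s)\le CKa_F(Ks)$. For a fixed large $K$ it follows that
\[
a_F(s)b_\sigma(s)\le\tfrac12a_F(Ks)b_\sigma(Ks)+CZ_F(\sigma).
\]
Iteration gives \eqref{eq:drift}.

Suppose $Cr_0\le s\le S/C$. Proposition \ref{prop:growth}(iii), for the wired box $B(s)$, supplies a state with $b_\sigma(s)\ge c\,\pi(s,S)$. For this state \eqref{eq:drift} gives $a_F(s)\pi(s,S)\le Ca_F(S)$. The remaining values of $s$ are covered by Proposition \ref{prop:growth}(i) and the monotonicity of $\pi$ in $s$. The reverse bound is \eqref{eq:sub}.
\end{proof}

\subsection{Loss of memory}\label{sect:memory}

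\begin{thm}\label{thm:mix}
Let $F,G$ be targets of radius at most $r_0$, and let $S\ge Cr_0$. There is a number $\lambda$, with $|\lambda|\le Ca_F(S)/a_G(S)$, such that every state $\sigma$ of radius $S$ satisfies
\[
|Z_F(\sigma)-\lambda Z_G(\sigma)|\le C(r_0/S)^c\,a_F(S)\,\mathbf 1\{\sigma\text{ is alive}\}.
\]
\end{thm}

\begin{proof}
With a constant $\tau>0$ to be chosen, let
\[
\Theta(s)=\inf_\lambda\ \sup_{\sigma\text{ of radius }s}\ \frac{|Z_F(\sigma)-\lambda Z_G(\sigma)|}{Z_G(\sigma)+\tau a_G(s)} .
\]
We show that $\Theta(KR)\le(1-c)\Theta(r)$ for a suitable $K$, whenever $r=R/(K_1K_2)$ exceeds a large multiple of $r_0$. In this argument $C$ does not depend on $K$.

Suppose $\lambda$ achieves the bound $\Theta$ at radius $r$, and put $\lambda_*=I_F(R)/I_G(R)-\lambda$. For a state $\sigma$ of radius $KR$ write
\[
Z=Z_G(\sigma),\qquad Y=Z_F(\sigma)-\lambda Z,\qquad y=w(\sigma)I_G(R)\le Z,\qquad \bar a=a_G(KR).
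\]
The event $J$ contributes $y$ to $Z$ and $\lambda_*y$ to $Y$. Averaging the bound at radius $r$ over the states defined by $J$ gives $|\lambda_*|y\le\Theta\,[y+\tau a_G(r)w(\sigma)]$. Since $a_G(r)\le CI_G(R)$,
\begin{equation}\label{eq:m1}
|\lambda_*|\le\Theta(1+C\tau).
\end{equation}
(If $w$ vanishes for all states, put $\lambda_*=0$ instead.) Averaging over the states defined by $\Phi\setminus J$, and using \eqref{eq:drift}, gives
\begin{equation}\label{eq:m2}
|Y-\lambda_*y|\le\Theta\big[Z-y+C\tau(\eta\bar a+Z)\big],\qquad\eta=K^{-c}.
\end{equation}
Next, Proposition \ref{prop:dec}(ii) gives $Z\le a_G(R)b_\sigma(R)\le C\eta\bar a+C(K)y$. So there is $q=q(K)\in(0,1)$ with $y\ge q(Z-C\eta\bar a)$, and therefore
\begin{equation}\label{eq:m3}
|y-qZ|\le y-qZ+2Cq\eta\bar a .
\end{equation}
Use the same $C$ in \eqref{eq:m1}--\eqref{eq:m3}, and put $\tau=q/(4C)$. Then
\begin{align*}
|Y-q\lambda_*Z|&\le|\lambda_*|\,|y-qZ|+|Y-\lambda_*y|\\
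&\le\Theta\big[(1-q+2C\tau)Z+(4q+\tau)C\eta\bar a\big]\\
&=\Theta\big[(1-q/2)Z+(16C+1)C\eta\,\tau\bar a\big].
\end{align*}
Choose $K$ so that $(16C+1)C\eta\le\frac12$. The number $\lambda+q\lambda_*$ does not depend on $\sigma$, and it achieves the bound $(1-q/2)\Theta$ at radius $KR$.

Iterate from a radius $s_0\asymp r_0$. Taking $\lambda=0$ there and using \eqref{eq:qm},
\[
\Theta(s_0)\le Ca_F(s_0)/a_G(s_0)\le Ca_F(S)/a_G(S).
\]
This proves the estimate. The bound on $|\lambda|$ follows by applying it to a state with $Z_G\ge c\,a_G(S)$.
\end{proof}

\section{Lengths of branches}\label{sect:len}

Put $m(s)=s^2a(s)$, so that $L_n\asymp m(n)$. Let $\A^z(s)$ be the translate by $z$ of $\A_{\{0\}}(s)$, and let $k=|z-z'|\vee1$. For $k\le s/3$, consider the disjoint boxes of radius $k/3$ about $z$ and $z'$, and wire $B(z;2k)$. By independence, \eqref{eq:qm} and Proposition \ref{prop:growth}(i),
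\begin{equation}\label{eq:two}
\P\big(\A^z(s)\cap\A^{z'}(s)\big)\le Ca(k)^2\pi(2k,s)\le Ca(k)a(s)\le C(s/k)\,a(s)^2 .
\end{equation}
For larger $k$ the probability is at most $Ca(s)^2$. Summing, we obtain
\begin{equation}\label{eq:second}
\E\Big[\#\{z\in B(4s):\A^z(s)\}^2\Big]\le C\,m(s)^2 .
\end{equation}

\subsection{A law of large numbers}

Let $h_n(\eps)=n^{-2}\,\E\,\#\big((\gamma_n^*)^{\eps n}\cap V_n\big)$.

\begin{prop}\label{prop:lln}
Let $x_n/n\to x$, $y_n/n\to y$ and $\gamma=T[x_n,y_n]$. For every $\eta>0$,
\[
\lim_{\eps\to0}\ \limsup_{n\to\infty}\ \P\left(\left|\frac{\#\gamma}{L_n}-\frac{\#\gamma^{\eps n}}{n^2h_n(\eps)}\right|>\eta\right)=0 .
\]
\end{prop}

\begin{proof}
Take $\eps\ll\vartheta\ll b\ll1\ll M$. Apply Theorem \ref{thm:mix} with $S=\vartheta n$, with $F=\{0\}$, and with $G$ the Euclidean disc of radius $\eps n$. By \eqref{eq:qm}, $|\lambda|\le Ca(\eps n)$, and $|\lambda|a_G(s)\le Ca(s)$ for $s\ge2\eps n$. Put
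\[
X_z=\mathbf 1\{z\in\gamma\}-\lambda\mathbf 1\{\gamma\text{ meets }z+G\},\qquad\text{so that}\quad\sum_zX_z=\#\gamma-\lambda\,\#\gamma^{\eps n}.
\]

If $z$ is at distance $k\le n$ from $\{x_n,y_n\}$, then $\E|X_z|\le Ca(k\vee1)\le Cn\,a(n)/(k\vee1)$. So the sites within $bn$ of the ends contribute at most $Cb\,m(n)$ in $L^1$. By \eqref{eq:local}, the sites outside $B(Mn)$ contribute nothing, with probability close to one. Let $U$ be the set of remaining sites. For $z,z'\in U$ let $k=|z-z'|\vee1$.

Suppose $k\le3\vartheta n$. Then $\E|X_zX_{z'}|\le Ca(k)a(bn)$. For $k\ge10\eps n$ this follows by applying the argument for \eqref{eq:two} to each of the four terms. For smaller $k$, use \eqref{eq:two} for the term without $\lambda$, and $|\lambda|\le Ca(k)$ for the others. These pairs contribute at most $C(b,M)\,\vartheta\,m(n)^2$ to $\E(\sum_UX_z)^2$.

Suppose $k>3\vartheta n$. Condition on the labels outside $B(z;\vartheta n)$. Each of the two events in $X_{z'}$ is determined by $\gamma\setminus B(z;\vartheta n)$, and so defines a state centered at $z$. That state can be alive only if the translate to $z'$ of $\A_F(\vartheta n)$, respectively $\A_G(\vartheta n)$, occurs. Theorem \ref{thm:mix} gives
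\[
|\E X_zX_{z'}|\le C(\eps/\vartheta)^c\,a(\vartheta n)^2 .
\]
Altogether,
\[
\E\Big(\sum_{z\in U}X_z\Big)^2\le C(b,M)\big[\vartheta+(\eps/\vartheta)^c\vartheta^{-2}\big]m(n)^2 .
\]
So $(\#\gamma-\lambda\#\gamma^{\eps n})/L_n$ is small in probability when $M,b,\vartheta,\eps$ are chosen in this order. The first moment bounds also show that $\#\gamma/L_n$ is tight.

Finally, apply Theorem \ref{thm:mix} to $\gamma_n^*$ at each site of $V_n$ and sum. This gives
\[
|L_n-\lambda n^2h_n(\eps)|\le C(\eps/\vartheta)^c\vartheta^{-1}L_n .
\]
Thus $\lambda$ may be replaced by $L_n/(n^2h_n(\eps))$.
\end{proof}

\subsection{Uniform bounds}

\begin{lem}\label{lem:gain}
For $1\le s\le S$, $\ m(s)\le C(s/S)^{1+c}\,m(S)$.
\end{lem}

\begin{proof}
By \eqref{eq:qm} and iteration, it suffices to show that $(S/s)\pi(s,S)\to\infty$ as $S/s\to\infty$. Suppose this quantity stays bounded along some sequence. For fixed $\eps$, \eqref{eq:qm} and \eqref{eq:triv} give, far enough along it,
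\[
\pi(\eps S,S)\le C\pi(s,S)/\pi(s,\eps S)\le C\eps .
\]
Let $\gamma^*$ be a subsequential limit of $S^{-1}\gamma^*_S$, and let $V=\{2\le|z|\le3\}$. Then $\E\Area((\gamma^*)^\eps\cap V)\le C\eps$ for all small $\eps$. By Fatou's lemma, the part of $\gamma^*$ in the interior of $V$ has Hausdorff dimension at most one. This contradicts the roughness theorem quoted in the Introduction.
\end{proof}

\begin{prop}\label{prop:unif}
For all $M,\eps,\eta>0$ there is $\delta>0$ such that, for large $n$, the following hold with probability at least $1-\eta$.
\begin{itemize}
\item[i.] Every path of $T$ in $B(Mn)$ of diameter at most $\delta n$ has at most $\eps L_n$ sites.
\item[ii.] For every $u\in B(Mn)$ there is a box of radius $\delta n$ all of whose sites are joined to $u$ by paths of $T$ of diameter at most $\eps n$.
\item[iii.] Every path of $T$ in $B(Mn)$ of diameter at least $\eps n$ has at least $\delta L_n$ sites.
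\end{itemize}
\end{prop}

\begin{proof}
(i) Let $s$ be a power of two. The sites $z$ of a path whose distance from the nearer end lies in $[s,2s)$ satisfy $\A^z(s)$. They are covered by two boxes $B(v;4s)$ with $v\in s\Z^2$. There are $O((Mn/s)^2)$ relevant boxes. By \eqref{eq:second} and Lemma \ref{lem:gain}, the largest number of sites with $\A^z(s)$ in any of them has mean at most
\[
C(Mn/s)\,m(s)\le CM(s/n)^c\,m(n).
\]
Sum over $s\le\delta n$ and use Markov's inequality.

(ii) Let $S=\eps n/20$ and $s=\delta_1n$. By \eqref{eq:reg}, the expected number of $v\in s\Z^2\cap B(Mn+5S)$ with $A(v;s,S)$ not regular is $o(S/s)$ as $\delta_1\to0$. Follow a tree path from $u$ to distance $5S$. Between the distances $2S$ and $3S$ it meets at least $cS/s$ boxes $B(v;s)$. So with high probability, for all $u$ at once, one of these has a regular annulus.

Let $\ell=S/\log^2(S/s)$. By Lemma \ref{lem:reg}(i), the path then meets a $p_-(\ell)$-open cluster of diameter at least $s$, and this cluster lies in $B(v;S)$. By Lemma \ref{lem:circ} we may assume that the cluster contains a circuit surrounding a box of radius $\delta n$. By (T2), the tree joins all sites of that box and of the cluster inside $B(v;S)$.

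(iii) By Proposition \ref{prop:growth}(ii), $\E[\#\Gamma;\In]\ge c\,m(R)$. By \eqref{eq:second}, $\E(\#\Gamma)^2\le Cm(R)^2$. Hence, for some $c_1>0$,
\begin{equation}\label{eq:heavy}
\P\big(\In,\ \#\Gamma\ge c_1m(R)\big)\ge c .
\end{equation}

Consider first a branch $\gamma=T[x_n,y_n]$ and a box $Q=B(z;bn)$, both fixed, with $x_n,y_n\notin B(z;2bn)$. Take $K$ from Lemma \ref{lem:peierls} and $R=\vartheta n$, where $\vartheta\ll b$. Call $v\in R\Z^2\cap B(z;0.9bn)$ \emph{heavy} if $\#(\gamma\cap B(v;R))\ge c_1m(R)$. Let $\Phi_v$ be the event that no point farther than $2KR$ from $v$ is heavy. It is determined by $\gamma\setminus B(v;KR)$. Proposition \ref{prop:dec} and \eqref{eq:heavy} give
\[
\P(\Phi_v,\ v\text{ is heavy})\ge c\,\P\big(\Phi_v,\ \gamma\text{ meets }B(v;R),\ \Good(v)\big).
\]
Only boundedly many of the events on the left can occur together. Summing over $v$ and using Lemma \ref{lem:peierls},
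\[
\P\big(\gamma\text{ meets }B(z;bn/2),\ \text{no point is heavy}\big)\le C\vartheta/b .
\]
So, except with this probability, if $\gamma$ meets $B(z;bn/2)$ then $\#(\gamma\cap Q)\ge c\,\vartheta^2L_n$.

A general path as in (iii) contains some $T[u,v]$ with $|u-v|\ge\eps n$. By (ii), $u$ and $v$ are joined to points $x_n,y_n$ of a fixed finite grid by tree paths of diameter at most $\eps n/100$. Take $b=\eps/10$, and choose $Q$ from a fixed finite family so that $B(z;bn/2)$ contains a site of $T[u,v]$ at distance at least $\eps n/3$ from both ends. Then $T[u,v]$ and $T[x_n,y_n]$ agree in $Q$. A union bound over the finitely many choices, with $\vartheta$ small, completes the proof.
\end{proof}

\section{Conclusion}\label{sect:conc}

All the estimates so far hold for both lattices. We now combine them with the convergence of $\F_n$.

\subsection{Convergence and the growth exponent}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
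\emph{Distances.} Let $n$ run through a sequence along which $\F_n$ converges in law. By Skorokhod's theorem we may assume almost sure convergence. For $\eps>0$, the area of $\gamma^\eps$ is a continuous function of the compact set $\gamma$. So $n^{-2}\#T[x_n,y_n]^{\eps n}$ tends in probability to $\Area(\gamma(x,y)^\eps)$, and $h_n(\eps)$ tends to a positive limit $h(\eps)$. By Proposition \ref{prop:lln}, the sequence $\#T[x_n,y_n]/L_n$ is Cauchy in probability, and its limit is
\begin{equation}\label{eq:d}
d(x,y)=\lim_{\eps\to0}\Area\big(\gamma(x,y)^\eps\big)/h(\eps)\quad\text{in probability}.
\end{equation}
This is a function of $\F$. It is positive for $x\ne y$ by Proposition \ref{prop:unif}(iii).

\smallskip\emph{The metric space.} Let $\mathcal T$ be the completion under $d$ of a fixed countable dense subset of the plane containing $o=0$. The following hold with probability close to one, uniformly in large $n$.
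\begin{itemize}
\item By Proposition \ref{prop:unif}(i,ii), the lattice approximations of a large finite part of the dense set form a fine net of $B(Mn)$ for the metric of $\mathbf T_n$.
\item By Proposition \ref{prop:unif}(iii), the embeddings are equicontinuous on $B(Mn)$.
\item By Proposition \ref{prop:unif}(iii) at scale $Mn$, and since $L_{Mn}\ge cML_n$, a ball of fixed radius about the root of $\mathbf T_n$ lies in $B(Mn)$ when $M$ is large.
\end{itemize}
These properties pass to the limit. Hence $\mathcal T$ has compact balls, and the identity map of the dense set extends to a continuous map $\phi$. Matching the points of the finite nets shows that $\mathbf T_n$ converges in probability in the pointed Gromov--Hausdorff sense, together with the embeddings. As a limit of trees whose edge lengths tend to zero, $\mathcal T$ is a real tree.

\smallskip\emph{The measure.} Move the mass of each site of $B(Mn)$ to the nearest point of a fine grid of spacing $\delta n$. By \eqref{eq:local}, all but a small expected fraction of the mass moves along a tree path of small diameter. By Proposition \ref{prop:unif}(i), it moves a small distance in $\mathbf T_n$.

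For fixed $\delta$ the resulting atomic measures converge as $n\to\infty$. Their limits are therefore Cauchy in probability as $\delta\to0$, and the measures of $\mathbf T_n$ converge to the same limit $\mu$. It is a function of $\F$, and $\phi$ maps it to area. Its support is full by Proposition \ref{prop:unif}(i,ii). This proves (i).

\smallskip\emph{The exponent.} From here on we use convergence along the full sequence. Let $n'=\lfloor bn\rfloor$. The variable $\#T[0,n'e_1]$ converges in law to a positive finite limit when divided by $L_{n'}$, and also when divided by $L_n$. So $L_{n'}/L_n$ has a positive finite limit for every $b>0$. Thus $L_n$ is regularly varying, with some index $D$. By \eqref{eq:qm} and Potter's bounds,
\begin{equation}\label{eq:exp}
\pi(s,S)=(s/S)^{2-D+o(1)}\qquad\text{as }S/s\to\infty .
\end{equation}
Lemma \ref{lem:gain} gives $D>1$. By (T2), a tree path with both ends outside a $\frac12$-open circuit stays in the cluster of the circuit between any two visits to it. So (P1) gives $\pi(s,S)\le C(s/S)^c$, and $D<2$. This proves (ii).

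\smallskip\emph{Minkowski content.} Let $b,b'\in[1,2]$. Apply Theorem \ref{thm:mix} with $S=n$ to the discs of radii $b\eps n$ and $\eps n$. The same $\lambda$ serves for $\gamma_n^*$ and for $\gamma^*_{b'n}$. Sum over $V_n$ and over $V_{b'n}$, use Proposition \ref{prop:growth}(iii), and let $n\to\infty$. This gives
\[
\frac{h(b\eps)}{h(\eps)}=\big(1+O(\eps^c)\big)\,\frac{h(b\eps/b')}{h(\eps/b')},
\]
uniformly in $b,b'$. The errors are summable over dyadic scales, so
\[
\log h(b\eps)-\log h(\eps)=\psi(b)+O(\eps^c)
\]
for some function $\psi$. This function is monotone and satisfies $\psi(b_1b_2)=\psi(b_1)+\psi(b_2)$, so $\psi(b)=\alpha\log b$. Summing the errors once more shows that $\eps^{-\alpha}h(\eps)$ has a positive finite limit. Since $h_n(\eps)\asymp\pi(\eps n,n)$, \eqref{eq:exp} gives $\alpha=2-D$. Now (iii) follows from \eqref{eq:d}.

\smallskip\emph{Invariance.} The space $\mathbf T$ is a limit in probability, so it does not depend on the dense set or the grids used above. By (iii), its construction from $\F$ commutes with rotations and dilations in the manner stated in (iv). The invariance of $\F$ completes the proof.
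\end{proof}

\subsection{Properties of the limit}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Part (i) follows from Proposition \ref{prop:growth}(iii) and Theorem \ref{thm:main1}(ii).

\smallskip\emph{Dimension.} Consider the points in a bounded region which lie on a branch of $\F$ at distance at least $b$ from both its ends. By \eqref{eq:exp} and Fatou's lemma, the expected number of boxes of side $\eps$ needed to cover them is at most $\eps^{-D+o(1)}$. So all branches have dimension at most $D$.

For the lower bound take $\gamma=T[x_n,y_n]$ and $Q$ as in the proof of Proposition \ref{prop:unif}(iii). For $\alpha<D$, \eqref{eq:two} and Potter's bounds give
\[
\E\Big[L_n^{-2}\sum_{z\ne z'\in\gamma\cap Q}\Big(\frac n{|z-z'|}\Big)^{\alpha}\Big]\le C(b)\sum_{2^j\le n}\frac{m(2^j)}{m(n)}\Big(\frac n{2^j}\Big)^\alpha\le C(b,\alpha).
\]
That proof uses only finitely many pairs $(\gamma,Q)$. So with probability at least $1-\eta$, every path of $T$ in $B(Mn)$ of diameter at least $\eps n$ contains a set of at least $\delta L_n$ sites for which this discrete energy is bounded by a constant. With probability at least $1-\eta$ this happens for infinitely many $n$.

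Every branch of $\F$ is a limit of lattice branches. Taking weak limits of the normalized counting measures, we find that almost surely every nonconstant branch carries a nonzero measure of finite $\alpha$-energy. By Frostman's criterion its dimension is at least $\alpha$. Let $\alpha\uparrow D$.

\smallskip\emph{Random walk.} On a tree the effective resistance is the distance. Croydon's theorem \cite[Section 7]{Cro} gives convergence of the annealed laws of the embedded processes under two hypotheses. One is the convergence in Theorem \ref{thm:main1}(i). The other is that the resistance $\mathcal R_n(\varrho)$ in $\mathbf T_n$, from the root to the complement of the ball of radius $\varrho$, satisfies
\[
\lim_{\varrho\to\infty}\liminf_{n\to\infty}\P\big(\mathcal R_n(\varrho)\ge u\big)=1\qquad\text{for every }u .
\]
If the ball of radius $2\varrho$ is covered by $N$ sets of diameter $\varrho/4$, then at each level below $\varrho/2$ at most $N$ edges lead to distance $\varrho$. The Nash-Williams inequality gives $\mathcal R_n(\varrho)\ge\varrho/(4N)$. Apply Theorem \ref{thm:main1}(i) at a scale $n'$ with $L_{n'}\asymp\varrho L_n$. It shows that $N$ is tight as $n\to\infty$, uniformly in $\varrho$. This verifies the hypothesis, and the same bound shows that the limiting process is recurrent.
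\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
The estimate on $a(n)$ is Proposition \ref{prop:growth}(iii). The proof of Theorem \ref{thm:main1}(i) used only convergence of $\F_n$ along a sequence. The covering bound needed for the random walk follows from Proposition \ref{prop:unif}, which holds at all large scales. The remaining assertions used only convergence along the full sequence.
\end{proof}

\appendix
\section{Appendix: two percolation estimates}

\begin{proof}[Proof of Lemma \ref{lem:mix}]
Let $E_\pm$ be the set of $p_\pm(\ell)$-open edges in $A(r,R)$. The event $\Mix_\ell(r,R)$ says that some edge set $E$ with $E_-\subset E\subset E_+$ has two distinct components crossing the annulus. Write $g(r,R)$ for its probability. We prove $g(r,R)\le C_*\alpha_4(r,R)$ by induction on $R$, counting probabilities for empty annuli as one. For $R\le100r$ the bound holds if $C_*$ is large.

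Otherwise take $E$ minimal. Removing an edge of $E\setminus E_-$ must split a crossing component into a part which meets the inner boundary and a part which meets the outer one. Call the end of such an edge with the larger label \emph{exceptional} (for SQ, either end).

If $A(4r,R/2)$ has no exceptional site, it has four alternating arms at level $p_-(\ell)$. This has probability at most $C'\alpha_4(r,R)$. If it has one, let $z$ be one with $|z|$ maximal. Then four independent events occur:
\begin{itemize}
\item a label at $z$ lies in $(p_-(\ell),p_+(\ell)]$;
\item $\Mix_\ell(r,|z|/2)$;
\item the translate to $z$ of $\Mix_\ell(2,|z|/4)$;
\item there are four alternating arms at level $p_-(\ell)$ across $A(2|z|,R/2)$.
\end{itemize}
By the induction hypothesis and (P3), the sum over $z$ of their joint probability is at most
\[
CC_*^2\,\big(p_+(\ell)-p_-(\ell)\big)\,\alpha_4(r,R)\sum_{1\le|z|\le R}\alpha_4(1,|z|)\le C''C_*^2\,\theta\,\alpha_4(r,R).
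\]
Here we used that the last sum is at most $CR^2\alpha_4(1,R)$ and that $R\le\ell$. The constants $C',C''$ do not depend on $\theta$ or $C_*$. Choosing $C_*\ge2C'$ and then $\theta\le1/(2C''C_*)$ closes the induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:circ}]
A cluster as in the statement crosses, in the short direction, one of a bounded number of rectangles of size $(s/4)\times3s$. Consider one of these, crossed from left to right. Explore its lowest open crossing, then the lowest one disjoint from it, and so on. By (P1) their number has a geometric tail. Every open crossing meets one of them.

Condition on the first $k$. The labels above the $k$-th crossing and outside the rectangle are unexplored. Replace the explored labels by independent copies, and consider the dyadic annuli of radius less than $s/8$ about the right end of the $k$-th crossing. By (P1), each contains the following, independently and with probability at least $c$: an open circuit to the right of the rectangle which surrounds a box of comparable size, and an open arc which starts on this circuit and winds counterclockwise through the upper two quadrants and the lower left one.

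Such an arc reaches the $k$-th crossing before it uses any explored label. Hence, except with probability $C\delta^c$, the cluster of that crossing contains a circuit surrounding a box of radius $\delta s$. Sum over $k$ and over the rectangles.
\end{proof}

\end{document}
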